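\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ld}{\ell^2_\downarrow}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title[Renormalization fixed points for hierarchical percolation]
{An index approach to the existence of renormalization fixed points for hierarchical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35, secondary 47H11, 82B28, 82B43}
\keywords{Weak Harnack inequality, fixed point index, hierarchical percolation, renormalization, multiplicative coalescent}

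\begin{abstract}
We prove that the renormalization map of long-range percolation on the hierarchical lattice has a non-zero fixed point for every block side $L\ge2$, throughout the low-dimensional range $\alpha<d<3\alpha$. This solves a problem of Hutchcroft. The proof uses no small or large parameter. It combines the fixed point index with a weak Harnack inequality for laws of cluster masses. We also find the order of the ranked masses and the tail of the largest one, and we give a non-existence result and an example.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence and localization of non-zero solutions of the distributional equation
\begin{equation}\label{eq:main}
X\overset{\mathrm{law}}{=}\sigma\,(X^1\sqcup\dots\sqcup X^B)^*,
\qquad B=L^d,\quad \sigma=L^{-(d+\alpha)/2},
\end{equation}
where $L\ge2$ and $d\ge1$ are integers and $\alpha>0$. The unknown is the law $\mu$ of a random element $X$ of $\ld$, the space of nonincreasing, nonnegative, square summable sequences. The $X^l$ are independent copies of $X$, and $\sqcup$ is the union of sequences, arranged in decreasing order. For $x\in\ld$, let $G(x)$ be the random graph in which vertex $i$ has mass $x_i$ and the edges $ij$ are present independently with probabilities $1-e^{-x_ix_j}$. Then $x^*$ is the ranked list of the masses of the components of $G(x)$. We write $\cR\mu$ for the law of the right-hand side of \eqref{eq:main}. Replacing $x_ix_j$ by a constant multiple only conjugates $\cR$ by a dilation.

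The map $\cR$ is the renormalization map of hierarchical percolation, in which two points at ultrametric distance $D$ are joined with probability of order $D^{-d-\alpha}$. Its iterates, started from a single vertex, give the rescaled cluster volumes in successive blocks. The model has a phase transition exactly when $\alpha<d$, see \cite{DG,KMT}, and its critical two-point function was estimated in \cite{H1}. For $d<3\alpha$, Hutchcroft \cite{H2} proved that the critical orbit is tight and stays away from zero. Tightness gives limit points but not fixed points, and he posed the existence of a non-zero fixed point as \cite[Problem 7.3]{H2}.

For hierarchical spin systems, non-Gaussian fixed points have been constructed in several ways. Bifurcation near the upper critical dimension was used in \cite{BS,CE}, a large number of spin components in \cite{GK}, and computer-assisted estimates in \cite{KW}. In those works the unknown is a function of one variable, whereas in \eqref{eq:main} it is a measure on an infinite-dimensional space.

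Our method comes from elliptic equations. Precup \cite{P} and Infante, Maciejewski and Precup \cite{IMP} compute the fixed point index on sets described by two different gauges, a norm and a weaker seminorm. A weak Harnack inequality turns information on the weak gauge into the estimates that the index requires. We carry this idea over to probability measures. The strong gauge is an exponential moment, the weak gauge is essentially a quantile, and the Harnack inequality bounds the former by the latter for solutions.

We prove that \eqref{eq:main} has a non-zero solution for \emph{every} $L\ge2$ whenever $\alpha<d<3\alpha$ (Theorem \ref{thm:exist}). This solution satisfies
\[
X_j\asymp j^{-(d+\alpha)/2d}\ \text{ a.s.},\qquad
-\log\Pp(X_1>r)\asymp r^{2d/(d-\alpha)}
\]
as $j,r\to\infty$, and it can be chosen on the boundary of the basin of attraction of zero. We do not prove uniqueness or convergence of the critical orbit, and we make no claim for $d\ge3\alpha$.

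\section{Operator equations on sets of probability measures}

Let $E$ be a Polish space with a distinguished point $0$, and let $\cP(E)$ be the set of its probability measures, with the weak topology. Fix a continuous $V\colon E\to[0,\infty)$ with $V(0)=0$. For $r>0$ define two affine gauges,
\[
|\mu|=\int V\,d\mu,\qquad \|\mu\|_r=\int\min\{V/r,1\}\,d\mu .
\]
They satisfy
\begin{equation}\label{eq:gauges}
\mu(V>r)\le\|\mu\|_r\le|\mu|/r .
\end{equation}
The gauge $\|\cdot\|_r$ is continuous on $\cP(E)$. If $E'\subset E$ is compact, then $|\cdot|$ is continuous on $\cP(E')$, and $\cP(E')$ is affinely homeomorphic to a compact convex subset of a Hilbert space. We may therefore use the following standard facts, see \cite[\S12]{GD}.

\begin{prop}\label{prop:index}
Let $C$ be a compact convex subset of a Banach space and let $O$ be open in $C$. Every continuous $f\colon\overline O\to C$ without fixed points on $\partial O$ has an integer index $\ind(f,O)$, and:
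\begin{itemize}
\item[(i)] the index vanishes if $f$ has no fixed point;
\item[(ii)] it is additive over disjoint open subsets of $O$ that together contain all the fixed points;
\item[(iii)] it is constant along homotopies without fixed points on $\partial O$;
\item[(iv)] it equals $1$ for a constant map with value in $O$.
\end{itemize}
\end{prop}

\subsection{Solutions on a compact state space}

\begin{thm}\label{thm:abs1}
Let $E'\ni0$ be compact, let $N\colon[0,t_0]\times\cP(E')\to\cP(E')$ be continuous, and let $0<\rho<\eta r$. Assume that
\begin{itemize}
\item[(a)] $|N(0,\mu)|<\rho$ if $|\mu|=\rho$;
\item[(b)] $N(t,\mu)\ne\mu$ if $\|\mu\|_r=\eta$ and $0\le t\le t_0$;
\item[(c)] $N(t_0,\mu)\ne\mu$ if $\|\mu\|_r\le\eta$.
\end{itemize}
Then $N(0,\cdot)$ has a fixed point with $|\mu|\ge\rho$ and $\|\mu\|_r<\eta$.
\end{thm}

\begin{proof}
Put $O_1=\{|\mu|<\rho\}$ and $O_2=\{\|\mu\|_r<\eta\}$. By \eqref{eq:gauges}, $\overline{O_1}\subset O_2$. By (a), the homotopy $(1-\tau)N(0,\cdot)+\tau\delta_0$ has no fixed point on $\partial O_1$, so $N(0,\cdot)$ has index $1$ on $O_1$. By (b) and (c) it has index $0$ on $O_2$. Its index on $O_2\setminus\overline{O_1}$ is therefore $-1$.
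\end{proof}

\begin{rem}
This is the computation that gives the middle solution in the multiplicity results of \cite[Section 2.3]{IMP}. The use of a forcing parameter $t$ to obtain index zero is classical, see \cite{DLN}.
\end{rem}

\subsection{Solutions under a Harnack condition}

Let $E_K\ni0$, $K\in\mathbb N$, be compact subsets of $E$, and let $N_K\colon[0,t_0]\times\cP(E_K)\to\cP(E_K)$ be continuous. Let $\cS\subset[0,t_0]\times\cP(E)$. In the application, $\cS$ is the solution set of a limiting equation.

\begin{thm}\label{thm:abs2}
Assume that there are $\rho,\eta>0$ with the following properties.
\begin{itemize}
\item[(H1)] For every $K$, $|N_K(0,\mu)|<\rho$ if $|\mu|=\rho$.
\item[(H2)] If $K_n\to\infty$, $\mu_n=N_{K_n}(t_n,\mu_n)$ and $\mu_n(V>r)\le\eta$ for some fixed $r$, then along a subsequence $(t_n,\mu_n)\to(t,\mu)\in\cS$ and $|\mu_n|\to|\mu|$.
\item[(H3)] The laws of $V$ under $\mu$, for $(t,\mu)\in\cS$, are tight, and $t<t_0$ on $\cS$.
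\end{itemize}
Then there is $(0,\mu)\in\cS$ with $|\mu|\ge\rho$.
\end{thm}

\begin{proof}
By (H3) we can fix $r>\rho/\eta$ such that $\|\mu\|_r<\eta$ on $\cS$. If (b) or (c) of Theorem \ref{thm:abs1} failed for infinitely many $N_K$, then \eqref{eq:gauges} and (H2) would give $(t,\mu)\in\cS$ with $\|\mu\|_r=\eta$ or $t=t_0$. This is impossible. So for large $K$ the map $N_K(0,\cdot)$ has a fixed point $\mu_K$ with $|\mu_K|\ge\rho$ and $\|\mu_K\|_r<\eta$. Now apply (H2) to $\mu_K$.
\end{proof}

Thus the a priori bound (H3) is needed only in the weak gauge, and only for the limiting equation.

\section{Applications to hierarchical percolation}

Constants may depend on $L,d,\alpha$. For $x\in\ld$ put $s(x)=\sum x_i^2$ and $q(x)=\sum x_i^3$. We use the following result of Aldous \cite[Proposition 5]{A}.

\begin{thm}\label{thm:aldous}
If $x\in\ld$, then $x^*\in\ld$ almost surely, and the law of $x^*$ depends continuously on $x$.
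\end{thm}

Write $x\preceq y$ if $y$ is obtained from $x$ by merging, increasing and adding masses. In that case the graphs can be coupled so that $x^*\preceq y^*$. A function is called \emph{monotone} if it is nondecreasing for $\preceq$. Examples are $x_1$, $s$, $q$ and $\prod_i\cosh(hx_i)$.

Let $Z(x)=\sum\omega_ix_i$, where the $\omega_i$ are independent uniform signs, and let $Y$ be a standard normal variable. For $\lambda\ge0$ define
\[
W_\lambda(x)=\log\E_\omega e^{\lambda Z(x)^2/2}
=\log\E_Y\prod_i\cosh(\sqrt\lambda\,Yx_i).
\]
We call a law on $\ld$ \emph{tempered} if it integrates $e^{W_\lambda}$ for every $\lambda$.

\begin{lem}\label{lem:W}
\emph{(i)} $W_\lambda$ is finite, continuous and monotone. Moreover $W_\lambda\ge\lambda s/2$, and $W_{a\lambda}\le aW_\lambda$ for $0\le a\le1$.

\emph{(ii)} A subset of $\ld$ on which every $W_\lambda$ is bounded is relatively compact.

\emph{(iii)} $\E e^{W_\lambda(x^*)}\le e^{W_{\lambda+1}(x)}$ for every $x\in\ld$.
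\end{lem}

\begin{proof}
(i) Finiteness and continuity follow by dominated convergence from
\[
\prod_i\cosh(hx_i)\le\exp\Big(|h|\sum_{i\le m}x_i+\frac{h^2}2\sum_{i>m}x_i^2\Big).
\]
Monotonicity is that of the product, and the two inequalities are Jensen's.

(ii) The function $s$ is bounded on the set. If the set is not relatively compact, it contains $x^n$ with $\sum_{i>n}(x_i^n)^2\ge c>0$. Since $x^n_n\to0$, we have $\liminf_n\prod_i\cosh(hx_i^n)\ge e^{ch^2/2}$. By Fatou's lemma $W_{1/c}(x^n)\to\infty$, a contradiction.

(iii) By Theorem \ref{thm:aldous} and Fatou's lemma we may assume that $x$ has finitely many non-zero terms, say $n$. As in the Edwards--Sokal coupling \cite{ES}, give each component an independent uniform sign and each vertex the sign of its component. A graph with $k$ edges has at least $n-k$ components. Hence, with $p_{ij}=1-e^{-x_ix_j}$, a sign vector $\omega$ occurs with probability at most
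\[
2^{-n}\prod_{i<j}\big(1-p_{ij}+2p_{ij}\mathbf 1_{\{\omega_i=\omega_j\}}\big)
\le2^{-n}\prod_{i<j}e^{x_ix_j\omega_i\omega_j}
\le2^{-n}e^{(\sum\omega_ix_i)^2/2}.
\]
Here we used $2-e^{-u}\le e^u$. Multiply by $e^{\lambda(\sum\omega_ix_i)^2/2}$ and sum over $\omega$.
\end{proof}

\subsection{Existence results}

In this subsection $\alpha<d<3\alpha$, so that
\begin{equation}\label{eq:range}
B\sigma^2<1,\qquad B\sigma>1,\qquad B^2\sigma^3<1 .
\end{equation}
Put $c_0=B\sigma/(B\sigma-1)$ and $t_0=1+c_0/\sigma$.

For $K\in\mathbb N$ let $\Pi_Kx=(x_1\wedge K,\dots,x_K\wedge K,0,\dots)$, and let $\Pi_\infty$ be the identity. Take $E=\ld$ and $E_K=\Pi_KE$. For $K\le\infty$, let $N_K(t,\mu)$ be the law of
\[
X'=\Pi_K(\sigma U^*),\qquad U=X^1\sqcup\dots\sqcup X^B\sqcup(t,0,0,\dots),
\]
where the $X^l$ are independent with law $\mu$. Thus the forcing is one extra cluster of mass $t$, and $N_\infty(0,\cdot)=\cR$. These maps are continuous by Theorem \ref{thm:aldous}. Let
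\[
\cS=\{(t,\mu):0\le t\le t_0,\ \mu\text{ is tempered},\ \mu=N_\infty(t,\mu)\}.
\]

Fix $b\in(B,\sigma^{-2})$ and $\vartheta\in(b\sigma^2,1)$. Choose $\lambda_0$ so that $b(\sigma^2\lambda+1)\le\vartheta\lambda$ for $\lambda\ge\lambda_0$, and set
\[
W=W_{\lambda_0},\qquad V=e^W-1 .
\]
The Cauchy--Schwarz inequality gives $(\sum_{l\le B}z_l\pm t)^2\le b\big(\sum z_l^2+t^2/(b-B)\big)$. Together with Lemma \ref{lem:W} this yields, for $\lambda\ge\lambda_0$, $t\le t_0$ and $K\le\infty$,
\begin{equation}\label{eq:step}
\E\big[e^{W_\lambda(X')}\mid X^1,\dots,X^B\big]
\le\exp\Big(C\lambda+\sum_lW_{\vartheta\lambda}(X^l)\Big).
\end{equation}
From this we derive the weak Harnack inequality, in which one quantile controls all moments.

\begin{thm}\label{thm:harnack}
There is $\eta>0$ with the following property. Suppose that $\mu$ is tempered, that $\mu=N_K(t,\mu)$ for some $K\le\infty$ and $t\le t_0$, and that $\mu(W>r)\le\eta$. Then, for all $m\ge1$ and $\lambda\ge0$,
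\[
\Big(\frac1{m!}\int W^m\,d\mu\Big)^{1/m}\le\max\{\vartheta^{-1},2r\},
\qquad \int e^{W_\lambda}\,d\mu\le C(\lambda,r),
\]
where $C(\lambda,r)$ does not depend on $K$, $t$ or $\mu$.
\end{thm}

\begin{proof}
Let $\xi=(W(X')-\vartheta\sum_lW(X^l))_+$. By \eqref{eq:step} and Lemma \ref{lem:W}(i), the conditional expectation of $e^\xi$ given the $X^l$ is at most a constant $A$. Put $e_m=\int W^md\mu/m!$, which is finite. The multinomial formula gives
\begin{equation}\label{eq:moments}
e_m\le A\sum_{j_1+\dots+j_B\le m}\vartheta^{j_1+\dots+j_B}e_{j_1}\cdots e_{j_B}.
\end{equation}
Choose $m_0\ge2$ such that $A(m+1)^B\vartheta^m\le\frac12$ for $m\ge m_0$, and let
\[
Q=\max\Big\{\vartheta^{-1},\ \max_{1\le j<m_0}e_j^{1/j}\Big\}.
\]
We claim that $e_m\le Q^m$ for all $m$. Suppose that $m\ge m_0$ and that the claim holds below $m$. The $B$ terms of \eqref{eq:moments} that contain $e_m$ contribute at most $e_m/2$. The others contribute at most $A(m+1)^B(\vartheta Q)^m\le Q^m/2$. This proves the claim.

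Now take $\eta=1/(4(2m_0)!)$. If $Q>\vartheta^{-1}$, then $Q^j=e_j$ for some $1\le j<m_0$. By the Cauchy--Schwarz inequality,
\[
Q^j\le r^j+\int_{\{W>r\}}W^j\,d\mu\le r^j+\big(\eta\,(2j)!\big)^{1/2}Q^j\le r^j+\tfrac12Q^j .
\]
Hence $Q\le2r$, and the first inequality follows.

In particular $\int e^{W/2Q}d\mu\le2$. For $0<a\le1$, \eqref{eq:step} and Jensen's inequality give $\int e^{aW}d\mu\le A(\int e^{\vartheta aW}d\mu)^B$. Finitely many applications bound $\int e^Wd\mu$ in terms of $r$. Finitely many applications of \eqref{eq:step} then bound $\int e^{W_\lambda}d\mu$.
\end{proof}

Next we show that zero is attracting in the strong gauge.

\begin{lem}\label{lem:inner}
There is $\rho>0$ such that $|N_K(0,\mu)|<|\mu|$ whenever $0<|\mu|\le\rho$ and $K\le\infty$.
\end{lem}

\begin{proof}
Let $X$ have law $\mu$, and put $Z=Z(X)$, $g(h)=\E\cosh(hZ)$ and $\theta=\sigma^2\lambda_0+1\le\vartheta\lambda_0/B$. By Lemma \ref{lem:W}(iii),
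\[
1+|N_K(0,\mu)|\le\E\, g(\sqrt\theta\,Y)^B .
\]
Since $|\mu|=\E e^{\lambda_0Z^2/2}-1$ and $\binom{2j}j\ge4^j/(2j)$, a comparison of power series gives
\[
0\le g(h)-1\le|\mu|\,\frac{h^2}{\lambda_0}\,e^{h^2/(2\lambda_0)} .
\]
At $h=\sqrt\theta\,Y$ the right-hand side has a finite $B$-th moment, because $B\theta<\lambda_0$. By convexity, $\E g(\sqrt\theta\,Y)-1=\E e^{\theta Z^2/2}-1\le\vartheta|\mu|/B$. Expanding $(1+(g-1))^B$, we obtain $|N_K(0,\mu)|\le\vartheta|\mu|+C|\mu|^2$ for $|\mu|\le1$.
\end{proof}

It remains to prove the a priori bound. The difficulty is that $s$ may be carried by clusters whose masses tend to zero. The next two lemmas describe this situation. Martingale estimates for $s$ and $q$ of the kind used here go back to \cite{A,AL}.

\begin{lem}\label{lem:small}
\emph{(i)} If $s(x)>4M^2$, then $\Pp(x_1^*\le M)\le2/s(x)$.

\emph{(ii)} If $x^n\neq0$, $q(x^n)\to0$ and $s(x^n)\to c\in[0,\infty]$, then in probability
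\[
s\big((x^n)^*\big)\to\frac c{1-c},\qquad
\frac{q\big((x^n)^*\big)}{q(x^n)}\to\frac1{(1-c)^3}.
\]
Both limits are read as $+\infty$ if $c\ge1$.
\end{lem}

\begin{proof}
We may assume that the sequences have finitely many non-zero terms, by monotonicity in (i) and by Theorem \ref{thm:aldous} in (ii). Let the edge $ij$ appear at an exponential time of rate $x_ix_j$, so that $G(x)$ is the graph at time $1$. Components of masses $y_i,y_j$ merge at rate $y_iy_j$. This raises $s$ by $2y_iy_j$ and $q$ by $3y_iy_j(y_i+y_j)$. So the drifts of $s$ and $q$ are
\[
s^2-\sum y_i^4\qquad\text{and}\qquad3sq-3\sum y_i^5,
\]
and their predictable quadratic variations grow at rates at most $2q^2$ and $18q\sum y_i^5$.

(i) Let $T$ be the first time at which some mass exceeds $M$. Before $T$ the drift of $1/s$ is at most $-(s-M^2)/(s+2M^2)\le-\frac12$. Hence $\E(T\wedge1)\le2/s(x)$.

(ii) Let $c<1$ and $q_n=q(x^n)$. Stop the pair $(s,q/q_n)$ when one of its coordinates exceeds $2(1-c)^{-3}$. We have $\sum y_i^p\le q^{p/3}$ for $p\ge3$. So before stopping, the drift of the pair is $(s^2,3sq/q_n)+O(q_n^{2/3})$ and its quadratic variation rates are $O(q_n^{2/3})$. By the inequalities of Doob and Gronwall, the pair is uniformly close in probability to $\big(c/(1-c\tau),(1-c\tau)^{-3}\big)$ at times $\tau\le1$, up to and including the stopping time. With probability tending to one it is therefore not stopped by time $1$, and the claim follows.

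If $c\ge1$, fix $c'\in(0,1)$ and look at time $\tau_n=c'/s(x^n)$. The graph at that time has the law of $G(\sqrt{\tau_n}\,x^n)$, to which the first case applies. Since $s$ and $q$ increase in time, we conclude by letting $c'\uparrow1$.
\end{proof}

Let $\widehat E=\ld\times[0,\infty)$, with the topology in which $(x,c)$ converges when every $x_i$ and the sum $s(x)+c$ converge. We call $c$ the \emph{dust}. This space is Polish, the sets $\{s+c\le M\}$ are compact, and $\ld$ with its usual topology is the subspace $\{c=0\}$. Unions (which add the dust) and dilations $a(x,c)=(ax,a^2c)$ are continuous. So are the functions
\begin{equation}\label{eq:tails}
(x,c)\mapsto c+\sum_{i>j}x_i^2,
\end{equation}
which decrease to $c$ as $j\to\infty$.

\begin{lem}\label{lem:dust}
Let $x^n\in\ld$ converge to $(x,c)$ in $\widehat E$, and let $(x^n)^*$ converge in law in $\widehat E$ to $(x',c')$. Then $c<1$, and almost surely
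\[
c'=\frac c{1-c},\qquad s(x')\ge\frac{s(x)}{(1-c)^2}.
\]
\end{lem}

\begin{proof}
All limits below are in probability, as first $n\to\infty$ and then $m\to\infty$. Let $z=(x_i^n)_{i>m}$, and let $y$ list the component masses of the subgraph of $G(x^n)$ on the vertices $i>m$. We have $s(z)\to c$ and $q(z)\le x^n_{m+1}s(x^n)\to0$. Since $s(y)\le s((x^n)^*)$ is tight, Lemma \ref{lem:small}(ii) forces $c<1$. The same lemma gives $s(y)\to\bar c:=c/(1-c)$, and $q(y)\le Cq(z)$ with probability tending to one.

By dominated convergence, $x_{m+1}\sum_{i\le m}x_i\to0$. Hence $q(y)\sum_{i\le m}x_i^n\to0$. Given $y$, this quantity bounds the expected sum of $y_k^2$ over the components that have an edge to $\{1,\dots,m\}$. So $(x^n)^*$ consists of at most $m$ masses together with a family whose maximum tends to $0$ and whose sum of squares tends to $\bar c$. For fixed $j$ it follows that
\[
\sum_{i>m}\big((x^n)_i^*\big)^2\le\bar c+o(1),\qquad
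\sum_{i>j}\big((x^n)_i^*\big)^2\ge\bar c-o(1).
\]
By the continuity of \eqref{eq:tails}, $c'=\bar c$.

Again fix $j$, and let $i\le j$. Given $y$, the total mass of the components of $y$ adjacent to $i$ has mean $x_i^ns(y)+O(q(y))$ and variance at most $x_i^nq(y)$. The total mass of those adjacent to two of the vertices $1,\dots,j$ has mean $O(q(y))$. So $G(x^n)$ contains $j$ disjoint connected sets of masses $x_i(1+\bar c)+o(1)$. Hence $\sum_{i\le j}(x_i')^2\ge(1-c)^{-2}\sum_{i\le j}x_i^2$, and we let $j\to\infty$.
\end{proof}

\begin{prop}\label{prop:apriori}
We have $t<t_0$ on $\cS$, and the measures $\mu$ with $(t,\mu)\in\cS$ form a relatively compact subset of $\cP(\ld)$.
\end{prop}

\begin{proof}
\emph{Step 1: large clusters.} This step is a form of the argument that bounds the largest cluster in \cite{H1}. Let $(t,\mu)\in\cS$ and let $X$ have law $\mu$. Choose the largest of the masses $X_1^1,\dots,X_1^B$. Any other one, of mass $u$, fails to be joined to it with probability at most $e^{-u^2}$, and $ue^{-u^2}\le1$. Therefore $\E X_1\ge B\sigma(\E X_1-1)$. As $\E X_1<\infty$, this gives $\E X_1\le c_0$. Since $X_1\ge\sigma t$, we get $t<t_0$. For $M\ge1$, Lemma \ref{lem:small}(i) gives
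\[
\tfrac12\,\mu(s>4M^2)\le\Pp(X_1>\sigma M)\le c_0/(\sigma M).
\]
So the measures are tight in $\widehat E$.

\emph{Step 2: the possible amounts of dust.} Let $(t_n,\mu_n)\in\cS$. Pass to a subsequence along which $t_n$ converges and $\mu_n$ converges in $\cP(\widehat E)$ to the law of some $(X,c)$. It suffices to show that $c=0$ almost surely.

Let $U^n$ be the union in the definition of $N_\infty(t_n,\mu_n)$, and let $\pi_n$ be the conditional law of $(U^n)^*$ given $U^n$. The random measures $\pi_n$ have tight means, so they form a tight sequence in $\cP(\widehat E)$. By Skorokhod's theorem we may assume, along a further subsequence, that $(U^n,\pi_n)$ converges almost surely, and we may apply Lemma \ref{lem:dust} pointwise. We obtain independent copies $(X^l,c^l)$ of $(X,c)$ with $\sum_lc^l<1$, and a further copy $(X',c')$, such that
\begin{equation}\label{eq:limit}
c'=f\Big(\frac1B\sum_lc^l\Big),\qquad
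s(X')\ge\frac{\sigma^2\sum_ls(X^l)}{(1-\sum_lc^l)^2},
\qquad\text{where }f(u)=\frac{B\sigma^2u}{1-Bu}.
\end{equation}
The function $f$ increases to infinity on $[0,1/B)$. So the essential supremum of $c$ is a fixed point of $f$, that is, either $0$ or
\[
v=B^{-1}-\sigma^2 .
\]
Suppose that it is $v$. Since $f(u)<u$ on $(0,v)$ and $\E c'=\E c$, the average of the $c^l$ takes only the values $0$ and $v$. By independence, $c=v$ almost surely.

Iterating \eqref{eq:limit}, we now see that $s(X)$ stochastically dominates $(B\sigma^2)^{-k}$ times the average of $B^k$ independent copies of itself. By the law of large numbers, $X=0$. Consequently
\begin{equation}\label{eq:pure}
s\to v\quad\text{and}\quad q\to0\quad\text{in probability under }\mu_n .
\end{equation}

\emph{Step 3: pure dust is repelling.} We rule out \eqref{eq:pure}. This is the only place where $d<3\alpha$ is used. Put $w=(B-1)\sigma^2$ and $\kappa=(B\sigma)^{-3}$. By \eqref{eq:range}, $w>v$ and $\kappa<1<B\kappa$. The function
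\[
\psi(x)=\frac{q(x)}{\big(w-\min\{s(x),v\}\big)^3}
\]
is continuous, monotone and comparable to $q$. If $0\le a\le v$ and $S=a+(B-1)v$, then $S<1$ and $\sigma^2S/(1-S)\le v$. Also $w-\sigma^2S/(1-S)=B\sigma^2(w-a)/(1-S)$, so that
\begin{equation}\label{eq:identity}
\frac{\sigma^3}{(1-S)^3}\Big(w-\frac{\sigma^2S}{1-S}\Big)^{-3}=\frac\kappa{(w-a)^3}.
\end{equation}

Fix $\varepsilon>0$ with $(1-\varepsilon)^3B\kappa>1$. Given $\delta\in(0,1)$, call $x$ \emph{typical} if $s(x)\ge v-\delta$ and $\psi(x)\le\delta^2$. For $x^1,\dots,x^B$ with union $x$, let $I$ be the set of $l$ such that $x^j$ is typical for all $j\ne l$. We claim that, if $\delta$ is small and $\psi(x^l)\le\delta$ for all $l$, then
\begin{equation}\label{eq:claim}
\psi(\sigma x^*)\ge(1-\varepsilon)\kappa\sum_{l\in I}\psi(x^l)
\quad\text{with probability at least }1-\varepsilon .
\end{equation}
Suppose that this fails along a sequence $\delta\to0$. Then $I\neq\emptyset$, $x\ne0$ and $q(x)\to0$. Along a subsequence, $\max_{l\in I}\min\{s(x^l),v\}$ tends to some $a$, and $s(x)$ has a limit in $[a+(B-1)v,\infty]$. The right-hand side of \eqref{eq:claim} is at most $(1-\varepsilon+o(1))\kappa(w-a)^{-3}q(x)$. By Lemma \ref{lem:small}(ii) and \eqref{eq:identity}, the left-hand side is at least $(1-o(1))\kappa(w-a)^{-3}q(x)$ with probability tending to one. This contradiction proves the claim.

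Fix such a $\delta$ with $\kappa(1+B\delta)\le1$. Then the right-hand side of \eqref{eq:claim} is at most $\delta$. Take $B$ independent samples of $\mu_n$, shrink each sample with $\psi>\delta$ by a dilation until $\psi=\delta$, and discard the cluster of mass $t_n$. This does not change which samples are typical. By monotonicity, \eqref{eq:claim} and independence,
\[
\int(\psi\wedge\delta)\,d\mu_n\ge(1-\varepsilon)^2B\kappa\,\mu_n(\text{typical})^{B-1}\int(\psi\wedge\delta)\,d\mu_n .
\]
By \eqref{eq:pure}, the factor in front of the last integral exceeds $1$ for large $n$. Hence $\mu_n=\delta_0$, which contradicts \eqref{eq:pure}.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:exist}
Let $L\ge2$, $d\ge1$ and $\alpha<d<3\alpha$. Then $\cR$ has a tempered fixed point $\mu$ with $\mu(\{0\})=0$.
\end{thm}

\begin{proof}
We apply Theorem \ref{thm:abs2}. Lemma \ref{lem:inner} gives (H1). Proposition \ref{prop:apriori} and the continuity of $V$ give (H3).

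For (H2), take $\eta$ from Theorem \ref{thm:harnack}. Measures on $E_K$ are tempered, so a sequence as in (H2) satisfies $\sup_n\int e^{W_\lambda}d\mu_n<\infty$ for every $\lambda$. By Lemma \ref{lem:W}(ii) it is tight. Let $(t,\mu)$ be the limit of a subsequence. Then $\mu$ is tempered by Fatou's lemma. Also $|\mu_n|\to|\mu|$ by uniform integrability, since $e^{2W}\le e^{W_{2\lambda_0}}$. Finally, $N_\infty$ is continuous, and $\Pi_{K_n}y^n\to y$ whenever $y^n\to y$ in $\ld$. So $\mu=N_\infty(t,\mu)$.

We obtain a tempered fixed point $\mu\ne\delta_0$ of $\cR$. Since $\mu(\{0\})=\mu(\{0\})^B$, it has no atom at zero.
\end{proof}

\subsection{Localization results}

Put $\gamma=2d/(d+\alpha)$, so that $B\sigma^\gamma=1$.

\begin{lem}\label{lem:growth}
For any $\alpha>0$, if $X$ is a tempered solution of \eqref{eq:main}, then there is $C$ such that $\E\prod_i\cosh(hX_i)\le e^{Ch^\gamma}$ for $h\ge1$.
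\end{lem}

\begin{proof}
Lemma \ref{lem:W}(iii) and the Cauchy--Schwarz inequality give
\[
\E e^{W_\lambda(X)}\le\big(\E e^{W_{B\sigma^2\lambda+B}(X)}\big)^B .
\]
Start from $\lambda=(B\sigma^2)^{-k}$ and iterate $k$ times. The final parameter is at most $1+B/(1-B\sigma^2)$, so $\E e^{\lambda Z(X)^2/2}\le e^{CB^k}$. For $h=\sigma^{-k}$ we have $hZ\le\lambda Z^2/2+B^k/2$ and $B^k=h^\gamma$. The other values of $h$ follow by monotonicity.
\end{proof}

\begin{thm}\label{thm:shape}
Let $\alpha<d$ and let $X$ be a non-zero tempered solution of \eqref{eq:main}. There are $c,C>0$ such that, for all large $r$,
\[
\exp\big(-Cr^{2d/(d-\alpha)}\big)\le\Pp(X_1>r)\le\exp\big(-cr^{2d/(d-\alpha)}\big),
\]
and such that almost surely $cj^{-1/\gamma}\le X_j\le Cj^{-1/\gamma}$ for all large $j$.
\end{thm}

\begin{proof}
Here $1<\gamma<2$ and $\gamma/(\gamma-1)=2d/(d-\alpha)$. Let $p(r)=\Pp(X_1>r)$. By Lemma \ref{lem:growth}, $p(r)\le2e^{Ch^\gamma-hr}$, and we optimize in $h$ to get the upper bound. For the lower bound, fix $r_0>0$ with $p(r_0)>0$ and put $a=1-e^{-r_0^2}$. Joining the largest clusters of the $B$ copies gives $p(B\sigma r)\ge a^{B-1}p(r)^B$ for $r\ge r_0$. So $p((B\sigma)^kr_0)\ge(ap(r_0))^{B^k}$. This is the lower bound, since $B=(B\sigma)^{2d/(d-\alpha)}$.

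Let $\Lambda(h)=\sum_i\log\cosh(hX_i)$. By Lemma \ref{lem:growth}, $\Pp(\Lambda(\sigma^{-k})>(C+1)B^k)\le e^{-B^k}$. By monotonicity, $\Lambda(\sigma^{-k})$ stochastically dominates a sum of $B^k$ independent copies of $\Lambda(1)\wedge1$. Chebyshev's inequality and the Borel--Cantelli lemma now give, almost surely,
\[
ch^\gamma\le\Lambda(h)\le Ch^\gamma\quad\text{for large }h .
\]
As $\gamma>1$, every $X_j$ is positive. From $j\log\cosh1\le\Lambda(1/X_j)$ we get $X_j\le Cj^{-1/\gamma}$ for large $j$. Using this and $\log\cosh u\le\min\{u,u^2\}$, we find for large $j$ and $h$ that
\[
ch^\gamma\le h\sum_{i\le j}X_i+h^2\sum_{i>j}\min\{X_j,Ci^{-1/\gamma}\}^2
\le C'hj^{1-1/\gamma}+C'h^2X_j^{2-\gamma}.
\]
Take $h=Mj^{1/\gamma}$, with $M$ so large that the first term on the right is at most $ch^\gamma/2$. Then $hX_j$ is bounded below by a positive constant.
\end{proof}

The solution can be chosen critical, in the following sense.

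\begin{prop}
Let $\alpha<d<3\alpha$. The non-zero tempered fixed points of $\cR$ form a compact set. It contains the law of some $X$ such that, for every $a\in(0,1)$, the law $\nu$ of $aX$ satisfies $\cR^k\nu\to\delta_0$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:apriori} and Theorem \ref{thm:harnack}, the set is relatively compact and each $\int e^{W_\lambda}d\mu$ is bounded on it. By Lemma \ref{lem:inner}, its elements satisfy $|\mu|\ge\rho$. By uniform integrability the set is closed, and $\int s\,d\mu$ attains its minimum on it. Let $X$ have a minimizing law.

Since $(ax)^*\preceq ax^*$ under a suitable coupling, the laws $\cR^k\nu$ decrease stochastically for $\preceq$. By Lemma \ref{lem:W} they are tight, and their limit points are tempered. The power sums $\sum_ix_i^p$, $p=2,3,\dots$, are monotone and continuous, and they determine $x$. So there is only one limit point, and it is a fixed point. Its mean value of $s$ is at most $a^2\E s(X)$, so it is $\delta_0$.
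\end{proof}

\subsection{Non-existence results}

The condition $\alpha<d$ in Theorem \ref{thm:exist} cannot be dropped.

\begin{thm}
If $\alpha\ge d$, then $\delta_0$ is the only tempered fixed point of $\cR$.
\end{thm}

\begin{proof}
Now $\gamma\le1$. Letting $h\to\infty$ in Lemma \ref{lem:growth} shows that $M=\sum_iX_i$ is bounded. By \eqref{eq:main}, $\operatorname{Var}M=B\sigma^2\operatorname{Var}M$. So $M$ is constant and $M=B\sigma M$, which settles the case $\alpha>d$.

Let $\alpha=d$, so that $B\sigma=1$, and iterate \eqref{eq:main} $k$ times. Each of the $B^k$ initial copies is never joined to the others with probability at least $p=\exp(-BM^2\sum_{j\ge0}\sigma^j)>0$. In that event its total mass $\sigma^kM$ lies in clusters of mass at most $\sigma^kM$. Hence
\[
\E\sum_iX_i\mathbf 1_{\{X_i\le\sigma^kM\}}\ge pM .
\]
The left-hand side tends to zero as $k\to\infty$, so $M=0$.
\end{proof}

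\subsection{Example}

Take the smallest block side $L=2$, and take $\alpha=2$, the usual hierarchical analogue of a short-range model. Theorem \ref{thm:exist} gives a non-zero fixed point in each of the dimensions $d=3,4,5$. For $d=3$ the equation is
\[
X\overset{\mathrm{law}}{=}2^{-5/2}\,(X^1\sqcup\dots\sqcup X^8)^* .
\]
By Theorem \ref{thm:shape}, the solution satisfies $X_j\asymp j^{-5/6}$ almost surely and $-\log\Pp(X_1>r)\asymp r^6$.

\end{document}
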